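\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{nonu-theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{properties}[theorem]{Properties}

\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathscr X}
\newcommand{\CC}{\mathscr C}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\TT}{\mathscr T}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\theenumi}{\alph{enumi}}
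\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{The Tsen--Lang bound over $\F_q((x,y))$ in almost all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d$ and all sufficiently large primes $p$, we prove that each form of degree $d$ in more than $d^3$ variables over $\F_p((x,y))$ has a nontrivial zero. The same holds, with the same bound on $p$, over the fraction field of every two-dimensional complete local domain of characteristic $p$ with finite residue field. No smoothness is assumed, and the number $d^3$ is optimal. The proof combines patching for rationally connected varieties with a reduction of arbitrary forms to such varieties.
\end{abstract}

\maketitle

%==============================================
\section*{Introduction}
%==============================================

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. Finite fields are $C_1$. By theorems of Lang, Nagata and Greenberg (\cite{Lan}, \cite{Nag}, \cite{Gre}), a function field or a Laurent series field in one variable over a $C_i$ field is $C_{i+1}$. So if $k$ is finite, a {\em semi-global field} over $k((x))$, that is, the function field of a curve over $k((x))$, is $C_3$. Patching studies such a field through overfields of three kinds, written $F_P$, $F_U$ and $F_{U,P}$ in \cite{CHHKPS}. Those of the third kind are iterated Laurent series fields, and are again $C_3$. The others are fraction fields of two-dimensional complete rings, the basic examples being
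\[ k((x,y))=\Frac k[[x,y]] \qquad\text{and}\qquad \Frac k[y][[x]] . \]

Whether these fields are $C_3$ is the two-variable case, over a finite field, of a classical question about Laurent series in several variables. The expected bound is known for diagonal forms over $k((x,y))$, by Weierstrass preparation \cite{CDLR}. Quadratic forms over two-dimensional henselian rings are treated in \cite{CTOP} and \cite{Hu}. For related results see \cite{Pum} on diagonal forms over $p$-adic function fields, and \cite{GK} on the variants of $C_i$ due to Kato and Kuzumaki. We know of no published result that gives the bound for all forms of some degree $d\ge 3$.

There are two difficulties. The first is that one cannot simply pass to the completions at discrete valuations. The local-global principle fails already for torsors under tori, both over semi-global fields and over fields such as $\mathbb C((x,y))$ \cite{CTPS}. Colliot-Th\'el\`ene, Harbater, Hartmann, Krashen, Parimala and Suresh expressed the obstruction through $\rm R$-equivalence, and computed it on the closed fiber for constant tori \cite{CHHKPS} and, in certain cases, for constant reductive groups \cite{CHHKPS2}. No comparable computation is available for hypersurfaces. The second difficulty is that a form may be so singular that all its zeros lie on a subvariety about which the degree and the number of variables say very little.

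We prove the expected bound for all forms of a given degree, outside finitely many characteristics. This is the shape that the Ax--Kochen theorem \cite{AK} has for $p$-adic fields. See Theorem~\ref{main} and Corollary~\ref{local}:

\begin{nonu-theorem}
Given $d_1,\dots,d_r\ge 1$, there is an integer $p_0$ with the following property. Let $F$ be a field of characteristic $p\ge p_0$ which is either
\begin{enumerate}
\item the fraction field of a two-dimensional excellent henselian local domain with finite residue field, or
\item a finite separable extension of $\Frac k[y][[x]]$, with $k$ finite.
\end{enumerate}
Then any forms over $F$ of degrees $d_1,\dots,d_r$ in more than $d_1^3+\dots+d_r^3$ variables have a common nontrivial zero.
\end{nonu-theorem}

The bound $p_0$ depends on the degrees alone, and not on the residue field, the singularity of the ring or the coefficients of the forms. We do not make it explicit. We do not treat the remaining primes, nor fields of mixed characteristic such as $\Frac\Z_p[[t]]$ and $\Q_p(t)$ (see Remark~\ref{limits}).

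The plan is to approximate the coefficients by elements of a semi-global subfield, where the Tsen--Lang theory applies, and then to correct the solution. For rationally connected varieties this can be done without computing the local-global obstruction, because approximate points of bounded precision already give exact points (Theorem~\ref{hensel}):

\begin{nonu-theorem}
Let $R$ be a two-dimensional excellent normal domain, complete with respect to a nonzero element $\Delta$. Let $G_1,\dots,G_u\in R[z_0,\dots,z_N]$ be forms that define a smooth projective scheme $Y$ over $R[1/\Delta]$ with separably rationally connected fibers. Then there is an $M$ such that $Y$ has a point over $\Frac R$ whenever some nonzero $z\in R^{N+1}$ satisfies
$G_i(z)\in \Delta^M (z_0,\dots,z_N)^{\deg G_i}$ for all $i$.
\end{nonu-theorem}

Here $M$ is independent of $z$. The usual implicit function theorems require a precision that grows as $z$ approaches the vertex of the affine cone.

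The main step is the reduction of singular forms to this case (Theorem~\ref{models}). In large characteristic, we show that the Tsen--Lang solutions over all semi-global fields can be found on finitely many smooth rationally connected families, defined over the finite field itself. We attach many chords to a curve in order to force its solution into a hypersurface of bounded degree. This is a variant of the triangles of Graber, Harris, Mazur and Starr \cite{GHMS}. We then make the coefficients of the hypersurface constant by viewing the same curve over the subfields $k((x^n))$ and letting $n$ grow.

Section~\ref{reminders} recalls the tools. Section~\ref{patching} proves the second theorem. Sections~\ref{curves} and~\ref{reduction} contain the reduction, and Section~\ref{forms} proves the first theorem. Section~\ref{examples} shows that the exponent is sharp.

%==============================================
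\section{Reminders}\label{reminders}
%==============================================

Products of projective spaces carry the Segre embedding. The {\em degree} of a morphism from a projective curve to a projective scheme is the degree of the pullback of $\OO(1)$.

\subsection{Rational curves}

A smooth projective geometrically connected variety $Y$ is {\em separably rationally connected} (SRC) if over an algebraic closure it has a {\em very free} curve, i.e., a morphism $f:\P^1\to Y$ such that $f^*T_Y$ is a sum of line bundles of positive degree. A point is SRC.

\begin{properties}\label{rc}\
\begin{enumerate}
\item\label{rc open} Being SRC is an open condition in smooth projective families. In characteristic zero it is equivalent to being rationally connected \cite[IV.3]{Kol96}.
\item\label{rc large} Let $Y$ be SRC over a large field, for example a field that is henselian for a nontrivial valuation. Then every rational point of $Y$ is $f(0)$ for some very free curve $f$ defined over the field (\cite[Theorem~1.4]{Kol99}; see \cite[\S3]{Wit} for large fields).
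\item\label{rc mrc} In characteristic zero, a smooth projective geometrically connected variety that is not rationally connected has a dominant rational map, defined over the ground field, to a variety of positive dimension that is not geometrically uniruled (\cite[IV.5]{Kol96}, \cite[Corollary~1.4]{GHS}).
\item\label{rc rigid} Let $V\to C$ be a projective morphism to a smooth curve over an algebraically closed field of characteristic zero. If a positive-dimensional family of sections passes through a point of $V$, then so does a rational curve contained in a fiber (the bend-and-break lemma for sections, \cite[\S3]{GHMS}).
\end{enumerate}
\end{properties}

Given $\pi:V\to\P^m$, we call a curve in $V$ {\em vertical} if $\pi$ contracts it. The next lemma holds in any characteristic.

\begin{lemma}\label{bend}
Over an algebraically closed field, let $V$ be projective, let $\pi:V\to\P^m$ be a morphism, and let $\sigma:C\to V$ be a morphism from a smooth connected projective curve, of degree at most $h$, where $h\ge1$ is an integer. Let $t$ be the dimension at $[\sigma]$ of the scheme of morphisms $\sigma'$ with $\pi\sigma'=\pi\sigma$. Let $c_1,\dots,c_\nu\in C$ be distinct, with $\nu\ge5$ and $\nu\dim V<t$. Then some $\sigma(c_i)$ lies on a vertical rational curve of degree at most $4h/\nu$.
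\end{lemma}

\begin{proof}
The $\sigma'$ that agree with $\sigma$ at all $c_i$ form a scheme of positive dimension at $[\sigma]$. View them as sections of $C\times_{\P^m}V\to C$, and polarize this fiber product by $H=\OO_V(1)+h\cdot(\text{fiber})$. The section $\sigma$ has $H$-degree at most $2h$. Apply the theorem of Miyaoka and Mori (\cite{MM}, \cite[Proposition~3.5]{Deb}) to a component that contains a one-parameter family of these sections through $\sigma$. It gives a rational curve of $H$-degree at most $4h/\nu$ through some $(c_i,\sigma(c_i))$. As $4h/\nu<h$, this curve lies in a fiber over $C$.
\end{proof}

\subsection{A uniform Hensel lemma}

\begin{lemma}\label{elkik}
Let $R$ be a noetherian ring and $\Delta\in R$. Let $S\to S'$ be a morphism of affine $R$-schemes of finite type, smooth outside the zero locus of $\Delta\mathfrak h$ for an ideal $\mathfrak h\subseteq\OO(S)$. Then every sufficiently large integer $a$ has the following property. Let $A$ be a noetherian $R$-algebra that is $\Delta$-adically complete and has no $\Delta$-torsion. Let $j>2a$, let $w\in S'(A)$, and let $v\in S(A/\Delta^j)$ lie over $w$, with $\mathfrak h(v)$ the unit ideal. Then some $v'\in S(A)$ over $w$ is congruent to $v$ modulo $\Delta^{j-a}$.
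\end{lemma}

\begin{proof}
The Jacobian ideal of a fixed presentation of $S$ over $S'$ contains a power of $\Delta\mathfrak h$, and this persists after base change by $w$. Now apply \cite[Lemme~1]{Elk}.
\end{proof}

\subsection{Ultraproducts}\label{ultra}

Let $k_1,k_2,\dots$ be finite fields whose characteristics tend to infinity. Fix a nonprincipal ultrafilter on the indices; {\em almost all} refers to it. The ultraproduct $k_\infty$ is a field of characteristic zero. A quantity is {\em bounded} if for almost all $j$ it is at most a constant independent of $j$.

A finite diagram of schemes of finite type over $k_\infty$ descends to a finitely generated subring $A\subset k_\infty$. The inclusion is induced by homomorphisms $A\to k_j$, defined for almost all $j$, and a given nonzero element of $A$ has nonzero image for almost all $j$. So a $k_\infty$-scheme $X$ of finite type induces $k_j$-schemes $X_j$, and a constructible property holds over $k_\infty$ if and only if it holds over almost all $k_j$. Conversely, integral closed subvarieties $Z_j$ of bounded degree in a fixed projective space are cut out set-theoretically by forms of bounded degree. Hence they are induced, as sets, by an integral closed subvariety over $k_\infty$.

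%==============================================
\section{The case of rationally connected varieties}\label{patching}
%==============================================

In this section $R$ is a two-dimensional excellent normal domain, complete with respect to a nonzero element $\Delta$, and $F=\Frac R$. We fix forms $G=(G_1,\dots,G_u)$ in $R[z_0,\dots,z_N]$ such that the scheme $Y\subseteq\P^N_{R[1/\Delta]}$ they define is smooth over $R[1/\Delta]$ with SRC fibers.

\begin{theorem}\label{hensel}
There is an integer $M$ with the following property. If a nonzero $z\in R^{N+1}$ satisfies $G_i(z)\in\Delta^M(z_0,\dots,z_N)^{\deg G_i}$ for all $i$, then $Y(F)\ne\varnothing$.
\end{theorem}

On a blow-up of $\Spec R$, the vector $z$ can be corrected locally. The local corrections can be made to agree if they are allowed poles, and rational curves on $Y$ supply corrections with poles. This is the idea behind the smoothing of combs (\cite[II.7]{Kol96}, \cite{Kol99}). We carry it out by successive approximation, as in the factorization theorems of \cite{HHK}, and we borrow the word ``spray'' from \cite{Gro}.

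\subsection{Sprays}

Let $W=\Spec R[z]/(G)$ be the affine cone, and let $J$ be the Jacobian matrix of $G$. Let $TW$ be the scheme of pairs $(z,\xi)$ with $G(z)=0$ and $J(z)\xi=0$. The morphisms $TW\to W\to\Spec R$ are smooth where $\Delta\ne0$ and $z\neq0$.

A {\em spray} is an affine $R$-scheme $S$ of finite type, together with a polynomial vector
\[ \Phi(\tau)=\Phi_0+\Phi_1\tau+\dots+\Phi_e\tau^e,\qquad \Phi_i\in\OO(S)[1/\Delta]^{N+1},\qquad G(\Phi(\tau))=0, \]
such that $(\Phi_0,\Phi_1)$ is given by a morphism $S\to TW$ that is smooth where $\Delta\ne0$.

\begin{lemma}\label{spray}
There is a spray $S$ with the following property. Let $\OO$ be a complete discrete valuation ring over $R$ in which $\Delta$ is nonzero and not a unit. Then for every $z\in W(\OO)$ with a unit coordinate, the point $(z,0)\in TW(\OO)$ lifts to $S(\OO)$.
\end{lemma}

\begin{proof}
For $e\ge0$, consider the $R[1/\Delta]$-scheme of pairs $(w,\lambda)$, where $\lambda$ is a scalar and $w(\tau)$ is a polynomial vector of degree $e$ that has no base point on $\P^1$ and satisfies $G(w)=0$. Put $\Phi(\tau)=(1+\lambda\tau)w(\tau)$. Giving $(w,\lambda)$ is the same as giving a morphism $f:\P^1\to Y$ of degree $e$ and a lift $(\Phi_0,\Phi_1)\in TW$ of its first order jet at $0$. Hence the map to $TW$ is smooth at $(w,\lambda)$ if $H^1(\P^1,f^*T_Y(-2))=0$ \cite[II.3.5]{Kol96}.

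Cover the smooth loci of these maps, for all $e$, by affine opens $S_1,S_2,\dots$. Let $\gamma_i$ be a finite set of generators of the $R[1/\Delta]$-algebra $\OO(S_i)$. We get sprays
\[ S^{(n)}=\coprod_{i\le n}\Spec R[\Phi_0,\Phi_1,\Delta^n\gamma_i], \]
where the $i$-th ring is taken inside $\OO(S_i)$.

Suppose that each $S^{(n)}$ fails, for some $\OO_n$ and $z^{(n)}$. Let $\OO^*$ and $z^*$ be their ultraproducts for a nonprincipal ultrafilter. Then $\OO^*$ is a henselian valuation ring. So is $\OO^*[1/\Delta]$, and its residue field $K^*$ is henselian for the induced valuation. This valuation is nontrivial, since $\Delta$ has positive value.

The vector $z^*$ defines a point of $Y(K^*)$. By Properties~\ref{rc}(\ref{rc large}) it is $f(0)$ for a very free curve $f$ over $K^*$. The curve $f(\tau^2)$ is again very free. Writing it as a polynomial vector in $\tau^2$ with constant term $z^*$, and taking $\lambda=0$, we get a point of some $S_i(K^*)$ over $(z^*,0)$. By smoothness it lifts to a point of $S_i(\OO^*[1/\Delta])$ over $(z^*,0)$. At this point $\Delta^{n_0}\gamma_i$ takes values in $\OO^*$ for some $n_0$. By \L o\'s's theorem, $(z^{(n)},0)$ lifts to $S^{(n)}(\OO_n)$ for almost all $n$, a contradiction.
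\end{proof}

\subsection{Patching}

\begin{proof}[Proof of Theorem~\ref{hensel}]
Let $S$ be as in Lemma~\ref{spray}. Choose $a\ge1$ such that every $\Delta^a\Phi_i$ has coordinates in $\OO(S)$, and such that Lemma~\ref{elkik} holds with $a$ for the following three morphisms: $W\to\Spec R$ and $TW\to W$, with $\mathfrak h=(z_0,\dots,z_N)$, and $S\to TW$, with $\mathfrak h=(1)$. Put
\[ s=2a+1,\qquad \mu=3a+1,\qquad M=6a+2 . \]

Let $z$ be as in the statement. By \cite{Lip} there is a regular scheme $\XX$, projective and birational over $R$, on which $(z_0,\dots,z_N)$ generates an invertible ideal $L^{-1}$. The $z_i$ are then generating sections of $L$, and $G(z)\equiv0$ modulo $\Delta^M$. Let $\XX_j\subset\XX$ be defined by $\Delta^j$, and let
\[ \TT=\ker\Bigl(J(z):L^{\oplus(N+1)}|_{\XX_s}\to\textstyle\bigoplus_i L^{\otimes\deg G_i}|_{\XX_s}\Bigr). \]
For an affine open $U\subseteq\XX_1$, let $A_U$ be the ring of sections over $U$ of the $\Delta$-adic completion of $\OO_\XX$. Where $L$ is trivial we fix a trivialization and treat sections of $L^{\oplus(N+1)}$ as vectors. The equations are homogeneous, so the choice does not matter.

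\smallskip
{\em Step 1: the patches.}
Let $\eta$ be a generic point of $\XX_1$. By Lemma~\ref{elkik}, $z$ is congruent modulo $\Delta^{5a+2}$ to a point of $W(\widehat\OO_{\XX,\eta})$. By Lemma~\ref{spray}, $(z,0)$ therefore lifts to $S(\OO_{\XX,\eta}/\Delta^{5a+2})$. This lift extends to an affine open neighborhood $U_\eta$ of $\eta$ in $\XX_{5a+2}$. We take $U_\eta$ irreducible, with regular reduced subscheme.

The complement of $\bigcup U_\eta$ in $\XX_1$ is finite. So $L$ is trivial on $U=\XX_1\smallsetminus\QQ$, for some finite set $\QQ$ of closed points of $\XX_1$ that lie in $\bigcup U_\eta$ and are not generic points. For $Q\in\QQ$, choose $h_Q\in\OO_{\XX,Q}$ that restricts to a uniformizer on the reduced curve. Let $\Gamma_Q\subset\XX$ be the prime divisor through $Q$ defined by $h_Q$. It is finite over the $\Delta$-adically complete ring $R$. So $\Gamma_Q\cap\XX_1$ is connected, and therefore consists of $Q$ alone. Put $\Gamma=\sum\Gamma_Q$.

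Enlarge $\QQ$ so that it contains many points on each component of $\XX_1$ that is contracted in $\Spec R$. The other components are affine. Then $\Gamma|_{\XX_1}$ is ample, so $U$ is affine. Also $H^1(\XX_s,\TT(\Gamma))=0$, as one sees by filtering $\TT$ by sheaves of rank at most one on integral curves.

Choose affine neighborhoods $U_Q\subseteq U_\eta$ of the points $Q$, containing no other point of $\QQ$, on which $h_Q$ defines $\Gamma$. Write $A_Q=A_{U_Q}$. The vanishing of $H^1$ shows that the map
\begin{equation}\label{split}
\TT(U)\oplus\bigoplus_Q\TT(U_Q)\longrightarrow\bigoplus_Q\TT(U_Q\smallsetminus Q),\qquad (\alpha,(\beta_Q))\mapsto(\alpha+\beta_Q/h_Q)
\end{equation}
is surjective.

\smallskip
{\em Step 2: local solutions.}
By Lemma~\ref{elkik} there are $z_U\in W(A_U)$ and $z_Q\in W(A_Q)$ congruent to $z$ modulo $\Delta^{5a+2}$. By the same lemma and the choice of $U_\eta$, there are $v_Q\in S(A_Q)$ over $(z_Q,0)$. For any $v_Q\in S(A_Q)$, put
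\[ \Psi(v_Q)=\sum_i\Phi_i(v_Q)\,(\Delta^\mu/h_Q)^i\ \in\ W(A_Q[1/h_Q]). \]
As $2\mu-a=5a+2$, the following holds with $j=5a+2$ and $\xi_Q=0$:
\begin{itemize}
\item[$(*)_j$] $z_U\equiv z$ modulo $\Delta^s$; each $v_Q$ lies over a point $(z_Q,\xi_Q)$ of $TW$; and $z_U\equiv\Psi(v_Q)$ modulo $\Delta^j$ on $U_Q\smallsetminus Q$.
\end{itemize}

\smallskip
{\em Step 3: successive approximation.}
Assume $(*)_j$, with $j\ge5a+2$, and write $z_U-\Psi(v_Q)=\Delta^j\delta_Q$. Both terms on the left are zeros of $G$, so Taylor's formula gives $J(z)\delta_Q\equiv0$ modulo $\Delta^s$. By \eqref{split},
\[ \delta_Q\equiv\alpha+\beta_Q/h_Q\pmod{\Delta^s}, \]
where $\alpha$ and $\beta_Q$ are vectors over $A_U$ and $A_Q$ that reduce to sections of $\TT$. We apply Lemma~\ref{elkik} three times.

First, $z_U-\Delta^j\alpha$ is a zero of $G$ modulo $\Delta^{j+s}$. So some $z_U'\in W(A_U)$ is congruent to it modulo $\Delta^{j+1}$. Second, $(z_Q,\beta_Q)$ is a point of $TW$ modulo $\Delta^s$. So some $\beta'_Q\equiv\beta_Q$ modulo $\Delta$ satisfies $J(z_Q)\beta'_Q=0$. Third, $j-\mu>2a$. So some $v'_Q\in S(A_Q)$ over $(z_Q,\xi_Q+\Delta^{j-\mu}\beta'_Q)$ is congruent to $v_Q$ modulo $\Delta^{j-\mu-a}$.

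In $\Psi(v'_Q)-\Psi(v_Q)$, the term with $i=0$ vanishes, and the term with $i=1$ is $\Delta^j\beta'_Q/h_Q$. The terms with $i\ge2$ are divisible by $\Delta$ to the power $(j-\mu-a)-a+2\mu=j+a+1$. Hence $z'_U$ and the $v'_Q$ satisfy $(*)_{j+1}$.

\smallskip
{\em Step 4: the limit.}
The corrections tend to zero. In the limit we obtain $z_U\in W(A_U)$ and $v_Q\in S(A_Q)$ with $z_U=\Psi(v_Q)$ on $U_Q\smallsetminus Q$. Now $\Psi(v_Q)$ has a pole of order at most $e$ along $\Gamma_Q$. So these vectors form a section of $L(e\Gamma)^{\oplus(N+1)}$ over the formal completion of $\XX$. By the theorem on formal functions it comes from a section over $\XX$. That section is a zero of $G$, and it is nonzero because $z_U\equiv z$ modulo $\Delta$. It defines a point of $Y(F)$.
\end{proof}

%==============================================
\section{Curves over a local field}\label{curves}
%==============================================

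In this section $k$ is a finite field, $K=k((x))$, and $m\ge1$. A {\em test} over $K$ is a triple $(C,E,g)$, where
\begin{itemize}
\item $C$ is a smooth projective geometrically connected $K$-curve,
\item $E$ is an effective divisor on $C$ of degree at least $2\operatorname{genus}(C)+1$, and
\item $g\in H^0(C,\OO(E))^m$.
\end{itemize}
Its {\em size} is $\kappa=\deg E$. We view $g$ as a morphism $C\to\P^m$ that maps $C\smallsetminus E$ to $\A^m$. If $V$ is projective with a morphism $\pi:V\to\P^m$, a {\em lift} of the test to $V$ is a morphism $z:C\to V$ with $\pi z=g$.

The divisor $E$ is very ample. So by Bertini's theorem $C\smallsetminus E$ contains a closed subscheme of degree $\kappa$ that is \'etale over $K$.

\subsection{Limits of lifts}

Let $T$ be a $K$-scheme of finite type, and let $\CC\to T$ be a flat projective family of curves. Let $g:\CC^\circ\to\A^m$ be a morphism on an open subset of $\CC$ that is dense in every fiber. Let $C_\nu$ be the fibers over a convergent sequence in $T(K)$, and let $C_0$ be the fiber over its limit. Suppose that the $C_\nu$ are smooth and geometrically connected, and that $C_0$ is geometrically reduced. We then say that the $(C_\nu,g)$ {\em converge} to $(C_0,g)$.

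\begin{lemma}\label{limit}
In this situation, let $z_\nu:C_\nu\to V$ be lifts of $g$ of degree at most $h$. After passing to a subsequence, their graphs converge to a closed $K$-subscheme $\Sigma\subset C_0\times V$ with the following properties.
\begin{enumerate}
\item\label{limit a} Over a dense open subset of $C_0$, the scheme $\Sigma$ is the graph of a $K$-morphism $z$ with $\pi z=g$. If $H_\nu\to H$ is a convergent sequence of forms of fixed degree with $H_\nu(z_\nu)=0$, then $H(z)=0$.
\item\label{limit b} Suppose that $C_0$ is nodal with smooth components, so that $z$ extends to each component. Over $\bar K$, the degrees in $V$ of the components of $\Sigma$ add up to at most $h$. The fiber of $\Sigma$ over a point of $C_0\cap\CC^\circ$ is a point or a connected union of vertical rational curves.
\end{enumerate}
\end{lemma}

\begin{proof}
The graphs have finitely many Hilbert polynomials. So they are $K$-points of a relative Hilbert scheme of $\CC\times V$ that is projective over $T$. As $K$ is locally compact, a subsequence converges to a $K$-point $[\Sigma]$. The condition $\pi=g$ on the part of a subscheme over $\CC^\circ$ is closed. So is the condition on a pair $(\Sigma,H)$ that $H$ vanish on $\Sigma$. Hence these conditions pass to the limit.

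The point $[\Sigma]$ is in the Zariski closure of the locus of graphs over smooth fibers. So there is a discrete valuation ring $\OO$ over $\bar K$, with residue field $\bar K$, and a morphism $\Spec\OO\to T$, such that $\CC_\OO$ has smooth generic fiber and $\Sigma_{\bar K}$ is the closed fiber of the closure of the graph of a rational map $\CC_\OO\dashrightarrow V$. The surface $\CC_\OO$ is regular at the generic points of its closed fiber, so the map is defined there. Thus $\Sigma\to C_0$ is an isomorphism over a dense open set, which proves (\ref{limit a}).

In (\ref{limit b}), the bound on the degrees follows from flatness. The singularities of $\CC_\OO$ are of type $A$. Resolving them, and then the rational map, gives a modification whose nontrivial fibers are connected unions of rational curves. The fibers of $\Sigma_{\bar K}$ are the images of the fibers of this modification.
\end{proof}

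\subsection{Smoothing}

\begin{lemma}\label{smoothing}
Let $C_0$ be a projective geometrically connected nodal $K$-curve of arithmetic genus $p_a$. Let $E_0$ be an effective divisor on its smooth locus, with $\deg E_0\ge2p_a+1$ and $H^1(C_0,\OO(E_0))=0$. Let $g_0\in H^0(C_0,\OO(E_0))^m$. Then some sequence of tests of size $\deg E_0$ converges to $(C_0,g_0)$, with $C_0\cap\CC^\circ=C_0\smallsetminus E_0$.
\end{lemma}

\begin{proof}
Deformations of a nodal curve are unobstructed, and a general one is smooth (see \cite[\S1]{DM}). So in a sufficiently ample embedding, $C_0$ is a smooth point of the Hilbert scheme, and smooth curves are dense near it. The scheme of effective divisors on the smooth locus of the universal curve is smooth over the Hilbert scheme. Near $[E_0]$, the spaces $H^0(\OO(E))^m$ form a vector bundle on it, because $H^1$ vanishes.

Thus $(C_0,E_0,g_0)$ is a smooth $K$-point of a parameter scheme $T$, and tests form a dense open subset near this point. By the implicit function theorem, the $K$-points of that subset accumulate at it.
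\end{proof}

%==============================================
\section{Reduction to rationally connected families}\label{reduction}
%==============================================

We use the notation of Section~\ref{ultra}, and put $K_j=k_j((x))$. Let $X\subseteq\P^m\times\P^N$ be a closed subscheme over $k_\infty$, with $m\ge1$. We write $\pi$ for every projection to $\P^m$.

A {\em model of complexity at most $e$} for $X_j$ is a closed subscheme $Y\subseteq X_j\times\P^e$ over $k_j$ such that
\begin{itemize}
\item $Y$ is cut out in $X_j\times\P^e$ by equations of degree at most $e$, and
\item for some nonzero polynomial $\theta_Y$ on $\A^m_{k_j}$ of degree at most $e$, the map $\pi:Y\to\P^m$ is smooth with SRC fibers over $\{\theta_Y\ne0\}\subseteq\A^m$.
\end{itemize}
Since $k_j$ is finite, there are finitely many such models for given $j$ and $e$.

\begin{theorem}\label{models}
Suppose there is a constant $c$ such that, for almost all $j$, every test over $K_j$, of any size $\kappa$, has a lift to $X_j$ of degree at most $c\kappa$. Then there is a constant $e$ such that, for almost all $j$, every test over $K_j$, of any size $\kappa$, has a lift of degree at most $e\kappa$ to a model of complexity at most $e$.
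\end{theorem}

Call a test of size $\kappa$ over $K_j$ {\em $(\ell,e)$-liftable} if it has a lift of degree at most $e\kappa$ either to a model of complexity at most $e$, or to an integral closed $k_j$-subvariety $Z\subseteq X_j$ of dimension at most $\ell$ and degree at most $e$. Call it {\em strictly $(\ell,e)$-liftable} if moreover, in the second case, the lift is killed by a form of degree $e$ over $K_j$ that does not vanish on $Z_{K_j}$.

Both properties persist when $e$ is increased. For each $Z$, fix a $k_j$-space $B_Z$ of forms of degree $e$ that is complementary to the forms vanishing on $Z$. The form in the definition can be taken to be a primitive vector of $B_Z\otimes k_j[[x]]$. These vectors form a compact set, and there are only finitely many $Z$ and finitely many models. So by Lemma~\ref{limit}, for fixed $C$ and $E$, strict liftability is a closed condition on $g\in H^0(C,\OO(E))^m$.

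\subsection{Attaching chords}

\begin{prop}\label{chords}
Suppose that for almost all $j$, all tests over $K_j$ are $(\ell,e)$-liftable. Then there is an $e'$ such that for almost all $j$, all tests over $K_j$ are strictly $(\ell,e')$-liftable.
\end{prop}

\begin{proof}
Suppose not. Then there are integers $e_j$, tending to infinity along the ultrafilter, and tests $(C,E,g)$ over $K=K_j$ that are not strictly $(\ell,e_j)$-liftable. We will show that these tests are strictly $(\ell,e')$-liftable for a bounded $e'$, which is a contradiction. We suppress the index $j$ on the tests, and all assertions are for almost all $j$. Let $\kappa$ be the size of the test, let $D=\max(1,\dim X)$, and let $\lambda=20D\kappa$.

\smallskip
{\em Step 1: the chords.}
The $K$-points of a proper subvariety are nowhere dense among the $K$-points of a smooth geometrically integral variety. So by Baire's theorem we can avoid countably many proper subvarieties at once. Since failure of strict liftability is an open condition, we may assume that $g$ is a generic point of $H^0(C,\OO(E))^m$ over a countable field of definition of $C$ and $E$. Let $k'\subset K$ be a countable field of definition of $C$, $E$ and $g$ that contains $k_j$.

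There is an \'etale $K$-algebra $A$ of degree $\lambda$ with $C(A)\ne\varnothing$. Applying Baire's theorem to a Weil restriction, we find $u,u'\in C(A)$ whose $2\lambda$ geometric points $u_i,u_i'$ are independent generic points of $C$ over $k'$. Since $E$ is very ample, each pair $(g(u_i),g(u_i'))$ is a generic point of $\A^m\times\A^m$ over $k_j$.

Glue the points $0$ and $1$ of $\P^1_A$ to $u$ and $u'$. This gives a nodal curve $C_0$. Geometrically it consists of $C$ and $\lambda$ disjoint lines, which we call {\em chords}. Extend $g$ to $C_0$ by $\tau\mapsto(1-\tau)g(u)+\tau g(u')$, and put $E_0=(20D+1)E+\infty_A$. Then
\[ \deg E_0=\kappa+2\lambda\ge2p_a(C_0)+1 . \]
The kernel of $\OO(E_0)\to\OO(E_0)|_C$ has degree $-1$ on each chord, so $H^1(C_0,\OO(E_0))=0$.

By Lemma~\ref{smoothing}, a sequence of tests of size $(40D+1)\kappa$ converges to $(C_0,g)$. After passing to a subsequence, they have lifts $z_\nu$ of degree at most $(40D+1)e\kappa$ to one and the same target. If the target is a model, Lemma~\ref{limit} lifts $(C,E,g)$ to it with the same bound on the degree, and we are done.

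So assume that the target is a subvariety $Z_j\subseteq X_j$. The $Z_j$ are induced by an integral variety $Z$ over $k_\infty$. By Lemma~\ref{limit} the generic map $g$ lifts to $Z_j$, so $Z$ dominates $\P^m$.

\smallskip
{\em Step 2: three cases.}
We choose a projective $k_\infty$-variety $V$ over $\P^m$ and a dominant rational map $\varphi:Z\dashrightarrow V$ over $\P^m$, according to the generic fiber $Z_\eta$ of $Z\to\P^m$.
\begin{itemize}
\item[(i)] If $Z_\eta$ is not geometrically irreducible, let $V$ be the normalization of $\P^m$ in the algebraic closure of $k_\infty(\P^m)$ in $k_\infty(Z)$. It is finite of degree greater than one over $\P^m$.
\item[(ii)] If $Z_\eta$ is geometrically irreducible and has a rationally connected resolution, let $V\to Z$ be a projective resolution of singularities, and let $\varphi$ be its inverse. By generic smoothness and Properties~\ref{rc}(\ref{rc open}), $V_j$ is a model of bounded complexity.
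\item[(iii)] Otherwise, use Properties~\ref{rc}(\ref{rc mrc}) to choose $V$ with $\dim V>m$, such that no vertical rational curve passes through a geometric generic point of $V$.
\end{itemize}
Represent $\varphi$ by a tuple of forms. Choose a form $H$ over $k_\infty$, not vanishing on $Z$, such that on $\{H\ne0\}$ the variety $Z$ is smooth and the tuple has no base point.

If $H_j(z_\nu)=0$ for infinitely many $\nu$, we are done by Lemma~\ref{limit}. So assume that $H_j(z_\nu)\neq0$ for all $\nu$. Then $Z_j$ has a smooth point over a regular extension of $k_j$. Hence $Z_j$, $Z$ and $V$ are geometrically irreducible.

The maps $(z_\nu,\varphi_jz_\nu)$ to the closure of the graph of $\varphi_j$ have degree at most $c'\kappa$, for a bounded integer $c'\ge1$. Apply Lemma~\ref{limit} to these maps. It gives a limit $\Sigma$, and lifts $z:C\to Z_j$ and $\sigma:C\to V_j$ of degree at most $c'\kappa$.

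In case (ii), the lift $\sigma$ finishes the proof. In case (i), $\Sigma$ gives a section of $V_j\to\P^m$ over $\bar K$ along each chord, that is, along a generic line. But the preimage in $V$ of a general line is geometrically integral, by Bertini's theorem if $m\ge2$ and trivially if $m=1$. The same then holds for $V_j$. As the degree of the cover is greater than one, case (i) does not occur.

It remains to treat case (iii). If $H_j(z)=0$ we are done, so assume that $H_j(z)\neq0$. Then $\sigma=\varphi_jz$. It is enough to find a form of bounded degree over $\bar K$ that vanishes on $\sigma(C)$ but not on $V_j$. Indeed, its pullback by $\varphi_j$ vanishes on $z(C)$ but not on $Z_j$. The forms of a given degree that vanish on $z(C)$ form a space defined over $K$, so one of them, defined over $K$, does not vanish on $Z_j$.

\smallskip
{\em Step 3: a good chord.}
The vertical rational curves of degree at most $c'$ sweep out a constructible subset of $V$ that is not dense. So they lie in a proper closed subset $V'\subset V$, and the same holds for $V'_j\subset V_j$. If $\sigma(C)\subseteq V'_j$ we are done, so assume otherwise.

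Let $t$ be the dimension at $[\sigma]$ of the scheme of lifts of $g$ to $V_j$. Apply Lemma~\ref{bend} with $h=c'\kappa$ and with $\nu=5\kappa$ points outside $\sigma^{-1}(V_j')$. Its conclusion is false, so $t\le5D\kappa$. The scheme of lifts is defined over $k'$. Therefore the field of definition $k'(\sigma)$ of $\sigma$ has transcendence degree at most $5D\kappa$ over $k'$.

The points $u_i,u_i'$ together have transcendence degree at least $2\lambda-5D\kappa$ over $k'(\sigma)$. Hence at most $5D\kappa$ of the pairs $(u_i,u'_i)$ fail to be generic points of $C\times C$ over $k'(\sigma)$. Also, for at most $\kappa$ chords do the components of $\Sigma$ over the chord have total degree greater than $c'$; here we count the components over the two nodes. There are $20D\kappa$ chords, so some chord has neither defect. Say it joins $u_i$ and $u'_i$.

Over this chord, $\Sigma$ gives a lift $\psi:\P^1\to V_j$ of degree at most $c'$. The points $\sigma(u_i)$ and $\sigma(u'_i)$ are outside $V'_j$, so they lie on no vertical rational curve of degree at most $c'$. By Lemma~\ref{limit}(\ref{limit b}), the fibers of $\Sigma$ over the two nodes therefore map to single points of $V_j$. Thus
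\begin{equation}\label{ends}
\psi(0)=\sigma(u_i),\qquad\psi(1)=\sigma(u_i').
\end{equation}

\smallskip
{\em Step 4: the hypersurface.}
Let $\Omega\subseteq V\times V$ be the constructible set of pairs $(\psi(0),\psi(1))$. Here $\psi:\P^1\to V$ runs over the morphisms of degree at most $c'$ such that $\pi\psi(\tau)=(1-\tau)b+\tau b'$ for some $b,b'\in\A^m$.

We claim that $\Omega$ is not dense. If it were, the $\psi$ that start at a geometric generic point $v$ of $V$ would form a family of dimension at least $\dim V>m$. A positive-dimensional subfamily would then have the same $b'$. By Properties~\ref{rc}(\ref{rc rigid}), a vertical rational curve would pass through $v$, which is false.

So some bihomogeneous form $\Theta$ over $k_\infty$ vanishes on $\Omega$ but not on $V\times V$. By \eqref{ends}, $\Theta_j(\sigma(u_i),\sigma(u'_i))=0$. Since $(u_i,u'_i)$ is generic over $k'(\sigma)$, the form $\Theta_j$ vanishes on $\sigma(C)\times\sigma(C)$.

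If $\Theta_j(v,\cdot)$ is nonzero on $V_j$ for some $v\in\sigma(C)(\bar K)$, it is the required form. Otherwise $\Theta_j(\cdot,v')$ vanishes on $\sigma(C)$ for every $v'\in V_j(\bar K)$, and for some $v'$ it is nonzero on $V_j$.
\end{proof}

\subsection{Descent to the finite field}

The hypersurface just found has coefficients in $K_j$ and depends on the test. We now move it into a finite set.

\begin{prop}\label{descent}
Fix $j$. If all tests over $K_j$ are strictly $(\ell,e)$-liftable, then all tests over $K_j$ are $(\ell-1,3e^2)$-liftable.
\end{prop}

\begin{proof}
Write $k=k_j$ and $K=K_j$, and let $(C,E,g)$ be a test of size $\kappa$. Let $n$ be prime to the characteristic, and put $K^{(n)}=k((x^n))$. Then $K/K^{(n)}$ is separable of degree $n$. The field $K^{(n)}$ is isomorphic to $K$ over $k$, so the hypothesis applies to tests over $K^{(n)}$.

Choose a closed point $u\in C\smallsetminus E$ whose residue field is separable of degree at most $\kappa$ over $K$. It has degree at most $n\kappa$ over $K^{(n)}$, and it is isomorphic to a closed point of the affine line over $K^{(n)}$. View $C$ as a curve over $K^{(n)}$ with $n$ geometric components, and glue it to $\P^1_{K^{(n)}}$ along this point. We obtain a geometrically connected nodal curve $C_0$, with
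\[ p_a(C_0)\le n(\operatorname{genus}(C)+\kappa-1). \]
Extend $g$ to the line by polynomials of degree less than $n\kappa$ that take the value $g(u)$ at $u$. The divisor $E_0=2E+n\kappa\cdot\infty$ has degree $3n\kappa\ge2p_a(C_0)+1$ over $K^{(n)}$, and $H^1(C_0,\OO(E_0))=0$.

Apply Lemma~\ref{smoothing}, then the hypothesis, then Lemma~\ref{limit}, all over $K^{(n)}$. We obtain a lift $z^{(n)}$ of $g$ on $C$, of degree at most $3en\kappa$ over $K^{(n)}$. Its target is defined over $k$. So $z^{(n)}$ is also a lift of the original test, and its degree over $K$ is at most $3e\kappa$. The target is either a model of complexity at most $e$, or a subvariety $Z$ of dimension at most $\ell$ and degree at most $e$. In the second case $z^{(n)}$ is killed by a primitive vector $H^{(n)}\in B_Z\otimes k[[x^n]]$.

If the first case occurs for some $n$, we are done. Otherwise there are infinitely many $n$ with the same $Z$ and the same constant term $H\in B_Z\smallsetminus\{0\}$ of $H^{(n)}$. As $H^{(n)}\equiv H$ modulo $x^n$, these forms converge to $H$. Lemma~\ref{limit}, applied to the constant family, gives a lift of degree at most $3e\kappa$ to $Z\cap\{H=0\}$. It lies in an irreducible component of this $k$-scheme. That component has dimension at most $\ell-1$ and degree at most $e^2$.
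\end{proof}

\begin{proof}[Proof of Theorem~\ref{models}]
By hypothesis there is an $e$ such that, for almost all $j$, all tests are $(\dim X,e)$-liftable. Apply Propositions~\ref{chords} and~\ref{descent} in turn, until all tests are $(-1,e)$-liftable for some larger $e$. At that stage every target is a model.
\end{proof}

%==============================================
\section{The case of forms of low degree}\label{forms}
%==============================================

\begin{theorem}\label{main}
Given $d_1,\dots,d_r\ge1$, there is an integer $p_0$ with the following property. Let $k$ be a finite field of characteristic at least $p_0$. Let $R_0$ be $k[[x,y]]$ or $k[y][[x]]$, and let $F$ be a finite separable extension of $\Frac R_0$. Then any forms over $F$ of degrees $d_1,\dots,d_r$ in $n>\sum d_i^3$ variables have a common nontrivial zero.
\end{theorem}

We may assume that $n=1+\sum d_i^3$. Suppose that the theorem is false. Then there are fields $k_j\subset F_j$ as in the statement, with characteristics tending to infinity, and systems of forms over $F_j$ without nontrivial zeros. We keep this notation until the end of Section~\ref{approx}.

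\subsection{The family}

The systems define a system $f=(f_1,\dots,f_r)$ over the ultraproduct $F_\infty$ of the $F_j$. Let $F'\subset F_\infty$ be generated over $k_\infty$ by $x$ and the coefficients of $f$. Let $b=(b_1,\dots,b_m)$ be a transcendence basis of $F'$ over $k_\infty$; then $m\ge1$.

For a suitable nonzero polynomial $\theta$, there is a finite \'etale $k_\infty[b,1/\theta]$-algebra $\Lambda\subset F'$ that contains the coefficients of $f$ and has a basis $\epsilon_1,\dots,\epsilon_\rho$. Let $X^\circ$ be the Weil restriction to $k_\infty[b,1/\theta]$ of the scheme $\{f=0\}\subseteq\P^{n-1}_\Lambda$. It parametrizes the $\Lambda$-lines in $\Lambda^n$ on which $f$ vanishes. So it is closed in the Grassmannian of $\rho$-planes in $n\rho$-space, and hence in a projective space $\P^N$ over $\{\theta\ne0\}$. Let $X$ be its closure in $\P^m\times\P^N$.

For almost all $j$, the inclusion $\Lambda\subset F_\infty$ induces a homomorphism $\Lambda_j\to F_j$ that carries $f$ to the given system. Let $b^{(j)}\in F_j^m$ be the image of $b$. An $F_j$-point of $X_j$ over $b^{(j)}$ would give a nontrivial zero of that system. Hence there is no such point.

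\begin{lemma}\label{tsen}
The scheme $X$ satisfies the hypothesis of Theorem~\ref{models}.
\end{lemma}

\begin{proof}
This is the argument of Tsen and Lang, with attention to degrees. Let $(C,E,g)$ be a test of size $\kappa$ over $K=K_j$. By Lemma~\ref{limit} we may perturb $g$, and so assume that $\theta(g)\ne0$. Pulling back $\Lambda_j$ by $g$ gives an \'etale $K(C)$-algebra $\Lambda_g$ with basis $\epsilon_1,\dots,\epsilon_\rho$. Let $\Lambda'$ be one of its field factors, of degree $\rho'$. Let $\Lambda'(a)$ be the $K$-space of elements of $\Lambda'$ whose coordinates in this basis lie in $H^0(C,\OO(aE))$.

The scheme of idempotents of $\Lambda$ is finite over $k_\infty[b,1/\theta]$. So the coordinates of an idempotent, multiplied by a fixed power of $\theta$, satisfy fixed monic equations over $k_\infty[b]$. It follows that $\Lambda'(a_0)$ spans $\Lambda'$ over $K(C)$, for some $a_0$ that depends only on $\Lambda$. By Riemann--Roch, for $a>a_0$,
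\[ \rho'(a-a_0-1)\kappa\ \le\ \dim_K\Lambda'(a)\ \le\ \rho'(a+1)\kappa . \]
For the upper bound, project $\Lambda'$ injectively to $\rho'$ of the coordinates.

For $z\in\Lambda'(a)^n$, a fixed power of $\theta(g)$ times $f_i(z)$ lies in $\Lambda'(d_ia+a_1)$, where $a_1$ depends only on $\Lambda$ and $f$. So the equation $f_i(z)=0$ amounts to at most $\rho'(d_ia+a_1+1)\kappa$ forms of degree $d_i$ over $K$. Since $n>\sum d_i^3$, we can fix $a$, independently of $j$ and of the test, such that
\[ n(a-a_0-1)>\sum_i d_i^2(d_ia+a_1+1). \]
Over $k_j((x))$, a system of forms has a nontrivial zero when the number of variables exceeds the sum of the squares of the degrees (\cite{Lan}, \cite{Nag}). So $f$ has a nontrivial zero in $\Lambda'(a)^n$.

Adding these zeros over all factors $\Lambda'$ gives a zero $z\in\Lambda_g^n$ that spans a $\Lambda_g$-line. After multiplication by a fixed power of $\theta(g)$, the Pl\"ucker coordinates of $\epsilon_1z\wedge\dots\wedge\epsilon_\rho z$ lie in $H^0(C,\OO(a_2E))$, for a fixed $a_2$. They define a lift to $X_j$ of degree at most $(a_2+1)\kappa$.
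\end{proof}

\subsection{Approximation by a semi-global field}\label{approx}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $e$ be given by Theorem~\ref{models}. The $b_i$ are algebraically independent over $k_\infty$. So for almost all $j$, no nonzero polynomial over $k_j$ of degree at most $e$ vanishes at $b^{(j)}$. Fix one $j$ for which this and all the preceding assertions hold. From now on write $k$, $F$ and $b$ for $k_j$, $F_j$ and $b^{(j)}$. We will find an $F$-point of $X_j$ over $b$, which is the desired contradiction.

Let $R$ be the integral closure of $R_0$ in $F$. It is a two-dimensional excellent normal domain, finite over $R_0$. Let $\omega\in R$ generate $F$ over $\Frac R_0$, and let $P\in R_0[T]$ be its minimal polynomial. Choose a nonzero $\Delta$ in the Jacobson radical of $R_0$ such that
\begin{itemize}
\item the coordinates of $b$ lie in $R_0[1/\Delta][\omega]$;
\item the discriminant of $P$ is a unit of $R_0[1/\Delta]$;
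\item $\theta_Y(b)$ is a unit of $R[1/\Delta]$, for each of the finitely many models $Y$ of complexity at most $e$.
\end{itemize}

If $R_0=k[[x,y]]$, change the coordinates $x,y$ so that $\Delta$ is, up to a unit, a distinguished polynomial in $y$. If $R_0=k[y][[x]]$, then up to a unit $\Delta$ is a power of $x$ times a monic polynomial in $y$. In both cases we may assume that $\Delta\in k[[x]][y]$. By Weierstrass division, $k[[x]][y]$ is $\Delta$-adically dense in $R_0$. The ring $R$ is $\Delta$-adically complete. Put $K=k((x))$.

The pullback $Y_b$ of each model to $R[1/\Delta]$ is smooth and projective with SRC fibers. It is defined by forms $G_i(b,z)$, where the $G_i$ are polynomials over $k$. We clear their denominators by a power of $\Delta$. If $b'\in R[1/\Delta]^m$, and a nonzero vector $z$ over $R$ satisfies $G_i(b',z)=0$, then
\[ G_i(b,z)=G_i(b,z)-G_i(b',z). \]
The right side is a form in $z$ whose coefficients tend to zero $\Delta$-adically as $b'$ tends to $b$. So Theorem~\ref{hensel} gives an $M'$, valid for all the models, such that
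\begin{equation}\label{transfer}
b'-b\in(\Delta^{M'}R)^m\ \text{ and }\ Y_{b'}(F)\ne\varnothing\quad\Longrightarrow\quad Y_b(F)\ne\varnothing .
\end{equation}

Approximate $P$ $\Delta$-adically by a monic polynomial $P_1\in k[[x]][y][T]$ of the same degree. If the approximation is close enough, then $P_1$ has nonzero discriminant, and by Newton's method it has a root $\omega_1\in R$ as close to $\omega$ as we wish. Approximate also the coefficients that express $b$ in terms of $\omega$. We obtain a tuple $g\in k[[x]][y,1/\Delta][T]^m$ such that $b'=g(y,\omega_1)$ satisfies the congruence in \eqref{transfer}.

Let $C_0\subset\P^2_K$ be the closure of the curve $P_1(y,T)=0$. It is geometrically reduced. The point $(y,\omega_1)\in C_0(F)$ lies over a generic point of $C_0$, because $y$ is transcendental over $K$. Choose smooth plane curves $C_\nu$ of the same degree that converge to $C_0$. With the restrictions of $g$, they underlie tests whose size is independent of $\nu$.

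By Theorem~\ref{models}, infinitely many of these tests lift to the same model $Y$, with degrees bounded independently of $\nu$. By Lemma~\ref{limit}(\ref{limit a}), $g$ lifts to $Y$ on a dense open subset of $C_0$. Evaluating at $(y,\omega_1)$ gives a point of $Y_{b'}(F)$. By \eqref{transfer}, $Y_b(F)\ne\varnothing$. Projecting to $X_j$ gives an $F$-point over $b$.
\end{proof}

\subsection{Henselian local rings}

\begin{cor}\label{local}
With $p_0$ as in Theorem~\ref{main}, let $A$ be a two-dimensional excellent henselian local domain of characteristic $p\ge p_0$ with finite residue field. Then any forms over $\Frac A$ of degrees $d_1,\dots,d_r$ in more than $\sum d_i^3$ variables have a common nontrivial zero.
\end{cor}

\begin{proof}
We may assume that the coefficients lie in $A$. Let $k$ be the residue field. The completion $\widehat A$ is a domain. By the Cohen--Gabber theorem \cite[Th\'eor\`eme~7.1]{GO}, it is finite and generically \'etale over a subring $k[[x,y]]$. So Theorem~\ref{main} gives a nonzero solution over $\widehat A$. By Artin approximation \cite{Pop} there are solutions over $A$ arbitrarily close to it, and a close enough one is nonzero.
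\end{proof}

In particular the corollary applies to all the fields $F_P$ attached to closed points of models of a semi-global field over $k((x))$, for $k$ finite of characteristic at least $p_0$.

%==============================================
\section{Examples}\label{examples}
%==============================================

For a finite field $k$, let $N_d$ be the norm form of its extension of degree $d$. This is a form of degree $d$ in $d$ variables. It has no nontrivial zero over any field in which $k$ is algebraically closed.

\begin{example}
The number of variables in Theorem~\ref{main} cannot be lowered. The classical form
\[ \sum_{0\le i,j<d}x^iy^jN_d(z_{ij}) \]
has degree $d$ in $d^3$ variables. Over $k((y))((x))$, its nonzero summands have distinct values modulo $d$ for the valuation of rank two. So it has no nontrivial zero over that field, nor over its subfields $k((x,y))$ and $\Frac k[y][[x]]$. For systems, use such forms in disjoint sets of variables.
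\end{example}

\begin{example}
Theorem~\ref{hensel} cannot in general be applied to the given hypersurface, or to a resolution of it. Let $q_1,\dots,q_e$ be forms of the same degree over $k((x,y))$, with $e\ge2$, and let $f=N_e(q_1,\dots,q_e)$. The zeros of $f$ over $k((x,y))$ are the common zeros of the $q_i$. So they are all singular points of $\{f=0\}$, however many variables there are. In this example one can pass to the system $(q_i)$ by hand. Theorem~\ref{models} replaces that step when the singular locus has no such description.
\end{example}

\begin{remark}\label{limits}
The restriction on the characteristic enters only through Proposition~\ref{chords}, which uses resolution of singularities, generic smoothness and the rationally connected quotient over $k_\infty$. Theorem~\ref{hensel} holds in all characteristics, including mixed characteristic. For a $p$-adic field two other inputs are missing. Lemma~\ref{tsen} needs the $C_2$ bound for systems with arbitrarily many equations, which \cite{AK} does not provide. Proposition~\ref{descent} needs subfields that play the role of $k((x^n))$.
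\end{remark}

\end{document}
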